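\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\,\bar\otimes\,}
\newcommand{\car}{\curvearrowright}

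\title[Relative solidity for arbitrary actions]{Relative solidity for arbitrary actions of biexact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the relative solidity conjecture of Ding and Drimbe: for any trace preserving action of a biexact group $\Gamma$ on a tracial von Neumann algebra $N$, a subalgebra of $N\rtimes\Gamma$ either intertwines into $N$ or has a relative commutant that is amenable relative to $N$. The result extends to relatively biexact groups, to approximate commutants, and to tensor products with biexact von Neumann algebras. As an application, for a group $\Lambda$ measure equivalent to a finite product of nonamenable biexact groups, we classify the direct factors of $\Lambda$ up to measure equivalence and, when $\Lambda$ is i.c.c., all tensor product decompositions of $L\Lambda$.
\end{abstract}

\maketitle

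\section{Introduction}

Following Gromov \cite{Gr93}, one calls countable groups $\Gamma$ and $\Lambda$ {\it measure equivalent} when some standard $\sigma$-finite measure space carries commuting measure preserving actions of $\Gamma$ and $\Lambda$, each of which is free and has a fundamental domain of finite measure. A basic question is how much of a direct product structure survives under this relation.

Monod and Shalom \cite{MS06} proved unique factorization for products of non-elementary torsion-free hyperbolic groups, and Sako \cite{Sa09} did so for products of nonamenable biexact groups. These results compare a product of $n$ groups with a product of at least $n$ groups. For ${\rm II}_1$ factors, Ozawa and Popa \cite{OP04} described all tensor product decompositions of the factor of a product of nonamenable i.c.c.\ biexact groups. Drimbe, Hoff and Ioana \cite{DHI19} joined the two directions. They showed that if an i.c.c.\ group $\Lambda$ is measure equivalent to a product of non-elementary hyperbolic groups, then every tensor product decomposition of $L\Lambda$ comes from a direct product decomposition of $\Lambda$ (see \cite{Dr23} for another class of groups). For general nonamenable biexact groups $\Gamma_1,\dots,\Gamma_n$, Ding and Drimbe \cite{DD25} classified the products of two i.c.c.\ groups that are measure equivalent to $\times_{i=1}^n\Gamma_i$.

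Our first result strengthens their theorem in two ways. It removes the i.c.c.\ hypothesis, and in the i.c.c.\ case it only asks for a decomposition of the von Neumann algebra.

\begin{main}\label{A}
Let $\Gamma_1,\dots,\Gamma_n$ be nonamenable biexact groups and let $\Lambda$ be a countable group that is measure equivalent to $\times_{i=1}^n\Gamma_i$.
\begin{enumerate}
\item For every decomposition $\Lambda=\Lambda_1\times\Lambda_2$ there is a partition $T_1\sqcup T_2=\{1,\dots,n\}$ such that $\Lambda_j$ is measure equivalent to $\times_{i\in T_j}\Gamma_i$ for $j=1,2$. Here $T_j$ is empty if $\Lambda_j$ is finite.
\item Suppose that $\Lambda$ is i.c.c.\ and $L\Lambda=P_1\ovt P_2$ for ${\rm II}_1$ factors $P_1,P_2$. Then there are a decomposition $\Lambda=\Lambda_1\times\Lambda_2$, a decomposition $L\Lambda=P_1^t\ovt P_2^{1/t}$ with $t>0$, and a unitary $u\in L\Lambda$ such that $P_1^t=uL(\Lambda_1)u^*$ and $P_2^{1/t}=uL(\Lambda_2)u^*$.
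\end{enumerate}
\end{main}

The obstacle to such a theorem has been the following conjecture from the introduction of \cite{DD25}: {\it if $\Gamma\car N$ is a trace preserving action of a biexact group and $P,Q\subset M=N\rtimes\Gamma$ are commuting von Neumann subalgebras, then $P\prec_MN$ or $Q$ is amenable relative to $N$.} Ozawa \cite{Oz04,Oz06} proved this for abelian $N$, and it is known for amenable $N$ \cite{HI16,DP23}. It also holds when $\Gamma$ is weakly amenable, by the work of Popa and Vaes \cite{PV14}, and when $N$ has the W$^*$CMAP, by work of Isono (see \cite{Is20} and the discussion in \cite{DD25}). The relative solidity theorem of \cite{DD25} is the case where $N=L^\infty(X)\rtimes\Sigma$ for a free ergodic action $\Gamma\times\Sigma\car X$, and $P,Q$ come from commuting subgroups of a group with the same orbits.

We prove the conjecture in full, and in a stronger form. For $S\subset\Gamma$, let $\Pi_S$ be the orthogonal projection of $L^2(N\rtimes\Gamma)$ onto the closed span of $\{Nu_g\mid g\in S\}$. Relative biexactness and small sets are recalled in Section~\ref{sec: biexact}.

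\begin{main}\label{B}
Let $\Gamma$ be biexact relative to a nonempty family $\cG$ of subgroups. Let $\Gamma\car N$ be any trace preserving action on a tracial von Neumann algebra, put $M=N\rtimes\Gamma$, and let $p\in M$ be a nonzero projection.
\begin{enumerate}
\item For every von Neumann subalgebra $P\subset pMp$, either $P\prec_MN\rtimes\Sigma$ for some $\Sigma\in\cG$, or $P'\cap pMp$ is amenable relative to $N$.
\item Let $Q\subset pMp$ be strongly nonamenable relative to $N$. For every $\varepsilon>0$ there are a finite set $F\subset\cU(Q)$, a number $\delta>0$ and a set $S\subset\Gamma$, small relative to $\cG$, such that $\|x-\Pi_Sx\|_2\le\varepsilon$ for all $x\in(pMp)_1$ with $\max_{v\in F}\|[x,v]\|_2\le\delta$.
\end{enumerate}
\end{main}

The conjecture is part (1) for $\cG=\{\{e\}\}$. In that case part (2) says that $Q'\cap pM^\omega p\subset N^\omega\rtimes\Gamma$. This is a relative form of Ozawa's $\omega$-solidity \cite{Oz10}; compare \cite{HI16} for amenable $N$ and \cite{KW26} for results based on derivations. The relative commutant in (1) cannot be replaced by the normalizer, as $L(\Z^2)\subset L(\Z^2\rtimes\SL_2(\Z))$ shows.

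Chifan, Toyosawa and Yang \cite{CTY26} recently showed that a finitely generated group which is hyperbolic relative to finitely many exact subgroups is biexact relative to them. They deduced relative solidity for its actions on amenable algebras. Theorem~\ref{B} applies to all trace preserving actions of such a group.

Our method also covers the biexact von Neumann algebras of Ding and Peterson \cite{DP23}.

\begin{main}\label{C}
Let $K$ and $N$ be tracial von Neumann algebras with $K$ biexact. Put $M=N\ovt K$ and let $p\in M$ be a nonzero projection.
\begin{enumerate}
\item For every von Neumann subalgebra $P\subset pMp$, either $P\prec_MN$ or $P'\cap pMp$ is amenable relative to $N$.
\item If $Q\subset pMp$ is strongly nonamenable relative to $N$, then $Q'\cap pM^\omega p\subset N^\omega\ovt K$ for every ultrafilter $\omega$.
\end{enumerate}
\end{main}

Finally, Theorem~\ref{A} yields prime factors from irreducible lattices which are not weakly amenable, and to which \cite{DHI19} therefore does not apply.

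\begin{mcor}\label{D}
If $\Lambda$ is an i.c.c.\ group as in Theorem~\ref{A}, then $L\Lambda$ is prime unless $\Lambda$ is a direct product of two nontrivial groups. In particular, $L(\cO^2\rtimes\SL_2(\cO))$ is prime whenever $\cO$ is the ring of integers of a totally real number field.
\end{mcor}

Let us describe the main idea when $M=N\ovt L\Gamma$. Biexactness makes a certain representation of $C^*_\lambda(\Gamma)\ot_{\rm alg}C^*(N,JMJ)$ continuous for the minimal norm. Extending it in the first variable gives a completely positive map that is only controlled on a weakly dense subalgebra of $M$. Approximation properties were used to repair this; see \cite[Remark 4.2]{DD25}. We extend in the second variable, which already contains all of $JMJ$. The first variable then only supplies commutation relations, and these pass to weak closures. The extension argument is a relative form of Lance's trick \cite[Section 3.6]{BO08}. For $N=\C$ it is close to the proof that a weakly nuclear tracial GNS representation generates an injective algebra \cite[Theorem 3.2.2]{Br06}.

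\medskip
{\bf Organization of the paper.} Section~\ref{sec: prelim} collects facts on intertwining, relative amenability and measure equivalence. In Section~\ref{sec: biexact} we derive the continuity statement from biexactness, along the lines of \cite{Oz04,BO08,DP23}. Theorems~\ref{B} and~\ref{C} are proved in Section~\ref{sec: solid}, and Theorem~\ref{A} and Corollary~\ref{D} in Section~\ref{sec: proofs}. As in \cite{Dr23,DD25}, the proof of Theorem~\ref{A} starts from the flip automorphism method of Isono and Marrakchi \cite{IM22}. Its second part follows the strategy of \cite{DHI19}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Terminology}
Groups are countable. Tracial von Neumann algebras $(M,\tau)$ have separable predual, with the exception of ultrapowers, and tensor products carry the product trace. We write $\cU(M)$ for the unitary group and $(M)_1$ for the unit ball, and we view $M$ as a subspace of $L^2M$. For $T\in\B(L^2M)$ put $T^\op=JT^*J$, so that $x^\op$ is right multiplication by $x\in M$. The basic construction $\langle M,e_N\rangle=(JNJ)'$ has its canonical trace $\Tr$, with $2$-norm $\|\cdot\|_{\Tr}$. If $\Gamma=\times_{i=1}^n\Gamma_i$, we write $\Gamma_T=\times_{i\in T}\Gamma_i$ and $\Gamma_{\hat i}=\times_{k\neq i}\Gamma_k$.

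Fix an orthonormal basis $(a_j)\subset N$ of $L^2N$. The {\it coefficients} of $x\in N\ovt K$ are the elements $x_j=(\tau\ot\id)((a_j^*\ot1)x)\in K$. We will use the noncommutative Grothendieck inequality in the following form; it plays a similar role in \cite{Oz10,DKEP23}.

\begin{lem}\label{lem: GT}
If $V$ is a bounded sesquilinear form on the C$^*$-algebra $K$, then $\sum_j|V(x_j,y_j)|\le2\|V\|\|x\|\|y\|$ for all $x,y\in N\ovt K$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{Ha85} there are states $\varphi_1,\varphi_2,\psi_1,\psi_2$ on $K$ with
$$|V(a,b)|\le\|V\|\big(\varphi_1(a^*a)+\varphi_2(aa^*)\big)^{1/2}\big(\psi_1(b^*b)+\psi_2(bb^*)\big)^{1/2}.$$
Parseval's identity gives $\sum_jx_j^*x_j=(\tau\ot\id)(x^*x)$ and $\sum_jx_jx_j^*=(\tau\ot\id)(xx^*)$. Now apply the Cauchy--Schwarz inequality to finite partial sums.
\end{proof}

\subsection{Intertwining-by-bimodules}

\begin{thm}[{Popa \cite[Theorem 2.1, Corollary 2.3]{Po06}}]\label{thm: Popa}
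Let $P\subset pMp$ and $N\subset M$ be von Neumann subalgebras, and let $\cU\subset\cU(P)$ be a subgroup generating $P$. The following are equivalent.
\begin{enumerate}
\item There are projections $p_0\in P$, $q_0\in N$, a normal $*$-homomorphism $\psi:p_0Pp_0\to q_0Nq_0$ and a nonzero partial isometry $w\in q_0Mp_0$ with $\psi(x)w=wx$ for all $x\in p_0Pp_0$.
\item No sequence $u_k\in\cU$ satisfies $\|E_N(xu_ky)\|_2\to0$ for all $x,y\in M$.
\item $P'\cap p\langle M,e_N\rangle p$ contains a nonzero projection of finite trace.
\end{enumerate}
\end{thm}

These conditions are denoted by $P\prec_MN$. We write $P\prec^s_MN$ if $Pq\prec_MN$ for all nonzero projections $q\in P'\cap pMp$, and we drop the subscript when $M$ is clear.

Now let $M=N\ovt K$, so that $\langle M,e_N\rangle=N\ovt\B(L^2K)$. Call a bounded subset of $L^2M$ {\it tight over $N$} if, for every $\varepsilon>0$, it lies within distance $\varepsilon$ of $L^2N\ot E$ for some finite dimensional $E\subset L^2K$. One may always take $E\subset K$, or $E=\ell^2F$ with $F$ finite if $K$ is a group algebra. Tightness is preserved under left multiplication by $\cU(N)$ and under right multiplication by a fixed element of $N\ot_{\rm alg}K$. If $K=K_1\ovt K_2$, a set which is tight over both $N\ovt K_1$ and $N\ovt K_2$ is tight over $N$.

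For a unital subalgebra $P\subset M$, let $z(P,N)$ be the supremum of the upward directed family of finite trace projections in $P'\cap\langle M,e_N\rangle$. The next lemma is a version of standard facts, cf.\ \cite[Lemma 2.4]{DHI19} and \cite[Lemma 33]{Sa09}.

\begin{lem}\label{lem: z}
Let $M=N\ovt K$ and $z=z(P,N)$, and let $\cU\subset\cU(P)$ be a subgroup generating $P$.
\begin{enumerate}
\item $z$ belongs to $M$ and commutes with the normalizer of $P$ in $M$.
\item A projection $q\in P'\cap M$ satisfies $Pq\prec N$ if and only if $qz\neq0$. Thus $P\prec^sN$ if and only if $z=1$.
\item If $\xi\in zL^2M$, then $(P)_1\xi$ is tight over $N$. Conversely, if $\xi\in L^2M$ and $\cU\xi$ is tight over $N$, then $\xi\in zL^2M$.
\item If $P_1,P_2\subset M$ commute and $z(P_1,N)z(P_2,N)\neq0$, then $P_1\vee P_2\prec N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The family defining $z$ is invariant under conjugation by the normalizer of $P$ and by $\cU(JKJ)$. Hence $z$ commutes with both, and $z\in(JMJ)'=M$.

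(2) If $qz\neq0$, then $qfq\neq0$ for some $f$ in the family, and a spectral projection of $qfq$ shows that $Pq\prec N$. The converse is immediate from Theorem~\ref{thm: Popa}(3).

(3) Let $f$ be in the family, $x\in(P)_1$ and $y\in M\subset L^2M$. For a finite rank projection $r\in\B(L^2K)$ we have
$$\|(1-1\ot r)xf(y)\|_2=\|(1-1\ot r)f(xy)\|_2\le\|(1-1\ot r)f\|_{\Tr}\|y\|,$$
which tends to $0$ as $r\to1$. The vectors $f(y)$ are dense in $zL^2M$, so the first assertion follows. The vectors $\xi$ for which $\cU\xi$ is tight form a closed subspace, invariant under $\cU$ on the left and $N\ot_{\rm alg}K$ on the right. It therefore equals $z'L^2M$ for a projection $z'\ge z$ in $P'\cap M$. If $q=z'-z$ were nonzero, tightness of $\cU q$ and Theorem~\ref{thm: Popa}(2) would give $Pq\prec N$, contrary to (2).

(4) Choose finite trace projections $f_j\in P_j'\cap\langle M,e_N\rangle$ with $\Tr(f_1f_2)>0$. Let $a$ be the element of minimal norm in the $\|\cdot\|_{\Tr}$-closed convex hull of $\{uf_1u^*\mid u\in\cU(P_2)\}$. It commutes with $P_1$ and $P_2$, and $\Tr(af_2)=\Tr(f_1f_2)>0$. Take a spectral projection of $a$.
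\end{proof}

We need two results of Drimbe, Hoff and Ioana. The first is a form of Ioana's ultrapower technique \cite{Io12}.

\begin{thm}[{\cite[Theorems 4.1 and 6.1]{DHI19}}]\label{thm: DHI}
Let $\Lambda$ be an i.c.c.\ group, $M=L\Lambda$, and let $\Delta:M\to M\ovt M$ be given by $\Delta(v_\lambda)=v_\lambda\ot v_\lambda$.
\begin{enumerate}
\item If $P,Q\subset M$ satisfy $\Delta(P)\prec M\ovt Q$, there is a decreasing sequence of subgroups $\Sigma_k<\Lambda$ with $P\prec L\Sigma_k$ for all $k$ and $Q'\cap M\prec L(\bigcup_kC_\Lambda(\Sigma_k))$.
\item Let $M=P_1\ovt P_2$ for ${\rm II}_1$ factors $P_1,P_2$. Suppose that for $j=1,2$ some subgroup $H_j<\Lambda$ satisfies $P_j\prec^sLH_j$ and $LH_j\prec^sP_j$. Then the conclusion of Theorem~\ref{A}(2) holds.
\end{enumerate}
\end{thm}

\subsection{Relative amenability}\label{sec: relam}
A subalgebra $Q\subset pMp$ is {\it amenable relative to} $N\subset M$ if $\tau|_{pMp}$ extends to a $Q$-central positive functional on $p\langle M,e_N\rangle p$ \cite{OP10}. It is {\it strongly nonamenable relative to $N$} if there is no nonzero projection $q\in Q'\cap pMp$ for which $Qq$ is amenable relative to $N$.

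In the latter case, every $Q$-central positive functional $\varphi$ on $p\langle M,e_N\rangle p$ that is normal on $pMp$ must vanish. Indeed, otherwise $\varphi|_{pMp}=\tau(h\,\cdot)$ for a nonzero positive $h\in L^1(Q'\cap pMp)$. Choose $c>0$ with $q=1_{[c,\infty)}(h)\neq0$ and put $b=h^{-1/2}q$. Then $\varphi(b\cdot b)$ shows that $Qq$ is amenable relative to $N$.

\subsection{Embeddings via measure equivalence}

\begin{nota}\label{nota: ME}
Let $\Gamma$ and $\Lambda$ be infinite groups that are measure equivalent via a coupling $(\Omega,m)$. After multiplying $\Omega$ by a free probability measure preserving action and passing to an ergodic component \cite{Fu99}, we may assume that $\Gamma\times\Lambda\car\Omega$ is free and ergodic. Let $X$ and $Y$ be fundamental domains for $\Lambda$ and $\Gamma$, respectively, and let $\nu$ be the normalized measure on $Y$. The condition $\lambda\cdot y:=c(\lambda,y)\lambda y\in Y$ defines a free ergodic action $\Lambda\car Y$ and a cocycle $c:\Lambda\times Y\to\Gamma$. In the same way $\Gamma$ acts on $X$.

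Consider the ${\rm II}_1$ factors $A=L^\infty(X)\rtimes\Gamma$ and $B=L^\infty(Y)\rtimes\Lambda$, with canonical unitaries $u_g$ and $v_\lambda$. The cocycle identity shows that
$$\beta(bv_\lambda)=\sum_{g\in\Gamma}bv_\lambda1_{\{c(\lambda,\cdot)=g\}}\ot u_g,\qquad b\in L^\infty(Y),\ \lambda\in\Lambda,$$
defines a trace preserving embedding $\beta:B\to B\ovt L\Gamma$, a version of the comultiplication of \cite{PV10}. Symmetrically we obtain $\alpha:A\to A\ovt L\Lambda$.
\end{nota}

For $S\subset\Gamma$ we have $\Pi_S\beta(bv_\lambda)=\beta(bv_\lambda1_{\{c(\lambda,\cdot)\in S\}})$. Hence $\Pi_S$ commutes with $E_{\beta(B)}$, and
\begin{equation}\label{eq: Fourier}
\|\Pi_S\beta(x)\|_2^2=\sum_{\lambda\in\Lambda}|\tau(xv_\lambda^*)|^2\,\nu(\{c(\lambda,\cdot)\in S\}),\qquad x\in L\Lambda.
\end{equation}

\begin{lem}\label{lem: beta}
The following statements hold, as do their analogues for $\alpha$.
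\begin{enumerate}
\item $\beta|_{L\Lambda}$ extends to a normal unital $*$-homomorphism $\B(\ell^2\Lambda)\to B\ovt\B(\ell^2\Gamma)$.
\item Let $\rho:L\Gamma\to\cM$ be a trace preserving embedding and $\cN\subset\cM$ a von Neumann subalgebra. If $(\id\ot\rho)\beta(L\Lambda)\prec B\ovt\cN$, then $\rho(L\Gamma)\prec\cN$.
\item If $x_k\in(L\Lambda)_1$ tends weakly to $0$, then $\|\Pi_S\beta(x_k)\|_2\to0$ for every finite $S\subset\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Identify $L^\infty(Y)\ovt\ell^\infty\Gamma$ with $L^\infty(\Omega)$ through $(y,g)\mapsto g^{-1}y$. The unitaries $\beta(v_\lambda)$ implement the action $\Lambda\car\Omega$. So the elements $\beta(v_\lambda)1_X\beta(v_{\lambda'})^*$ are matrix units whose diagonal sums to $1$, and they define the extension.

(2) Take a nonzero finite trace projection $f\in B\ovt\langle\cM,e_\cN\rangle$ commuting with the unitaries $(\id\ot\rho)\beta(v_\lambda)$. These unitaries normalize $L^\infty(Y)\ovt\langle\cM,e_\cN\rangle$, so they commute with $a=(E_{L^\infty(Y)}\ot\id)(f)$. Viewing $a$ as a function on $Y$, this means that
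$$a(\lambda\cdot y)=\rho(u_{c(\lambda,y)})\,a(y)\,\rho(u_{c(\lambda,y)})^*.$$
Extend $a$ to $\Omega$ by $a(gy)=\rho(u_g)a(y)\rho(u_g)^*$. The extension is $\Gamma$-equivariant and $\Lambda$-invariant. By ergodicity $\Tr(a(\cdot))$ is constant, and this constant is positive and finite. Since each $gX$ is a fundamental domain for $\Lambda$, the nonzero positive finite trace element $\int_Xa\,dm$ commutes with $\rho(L\Gamma)$. Take a spectral projection.

(3) We have $\{c(\lambda,\cdot)=g\}=Y\cap\lambda^{-1}g^{-1}Y$. The measure of this set tends to $0$ as $\lambda\to\infty$, because $L^2(\Omega)$ is a multiple of the regular representation of $\Lambda$. Now use \eqref{eq: Fourier}.
\end{proof}

\subsection{Recovering measure equivalence from intertwining}
The next lemma is due to Sako \cite[proof of Theorem 30]{Sa09}; see also \cite[Section 2.5]{DD25}. We include the argument in our notation.

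\begin{lem}\label{lem: Sako}
In Notation~\ref{nota: ME}, suppose that $\Gamma=G_1\times G_2$, $\Lambda=\Lambda_1\times\Lambda_2$ and $\beta(L\Lambda_j)\prec^sB\ovt LG_j$ for $j=1,2$. Then $\Lambda_j$ is measure equivalent to $G_j$ for $j=1,2$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem: z}(3) and \eqref{eq: Fourier} there is a finite $F\subset\Gamma$ such that $\nu(\{c(\lambda,\cdot)\in G_jF\})\ge1/2$ for all $\lambda\in\Lambda_j$. Thus $\langle1_{\lambda G_jY},1_{G_jF^{-1}Y}\rangle\ge m(Y)/2$ in $L^2(\Omega/G_j)$ for these $\lambda$, and this Hilbert space has a nonzero $\Lambda_j$-invariant vector. A level set gives a $G_j\times\Lambda_j$-invariant set $E_j\subset\Omega$ such that $E_j/G_j$ has finite positive measure. Translates of $E_j$ under $\Gamma\times\Lambda$ have the same properties, so by ergodicity we may assume that $m(E_1\cap E_2)>0$.

For $s\in\Omega$ let $a_j(s)$ be the number of $G_j$-orbits in $E_j\cap\Gamma s$. This function is $\Gamma\times\Lambda_j$-invariant and integrable over $Y$. Replacing $E_j$ by $E_j\cap\{a_j\le k\}$ for large $k$, we may assume that it is bounded. Let $b_j(s)$ be the number of $\Lambda_j$-orbits in $E_j\cap\Lambda s$, a $G_j\times\Lambda$-invariant function. Inside a $\Gamma$-orbit, each $G_1$-orbit meets each $G_2$-orbit exactly once, and likewise for $\Lambda$. Therefore
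$$0<\int_Xb_1b_2\,dm=m(E_1\cap E_2)=\int_Ya_1a_2\,dm<\infty.$$
So $0<b_j<\infty$ on a non-null set. For large $k$, the set $E_j\cap\{b_j\le k\}$ is non-null, is $G_j\times\Lambda_j$-invariant, and has finite measure quotients by both $G_j$ and $\Lambda_j$. It is the required coupling.
\end{proof}

\section{Biexactness and bimodules at infinity}\label{sec: biexact}

\subsection{Bimodules in ultrapowers}
Let $\omega$ be an ultrafilter on an arbitrary set. We view $L^2(M^\omega)$ as a subspace of the Hilbert space ultrapower $(L^2M)^\omega$, on which each $T\in\B(L^2M)$ induces an operator $T^\omega$. The left and right actions of $M$ on $L^2(M^\omega)$ are normal.

\begin{nota}\label{nota: H}
Let $M=N\ovt K$ and let $\cH\subset L^2(M^\omega)$ be a closed $M$-$M$-subbimodule. Compressing $T^\omega$ to $\cH$ defines a u.c.p.\ map $\Theta:\B(L^2M)\to\B(\cH)$. Its restriction $\pi$ to $C^*(M,JMJ)$ is a $*$-homomorphism, normal on $M$ and on $JMJ$. In particular $\Theta$ is $C^*(M,JMJ)$-bimodular. Put
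$$\cC=C^*(N,JMJ)\subset\B(L^2M),$$
and note that $\cC$ commutes with $K$. We say that $\cH$ has {\it property $(*)$} if there is a weakly dense unital C$^*$-subalgebra $K_0\subset K$ such that
$$K_0\ot_{\rm alg}\cC\ni a\ot T\longmapsto\pi(a)\pi(T)\in\B(\cH)$$
is continuous for the minimal tensor norm.
\end{nota}

We will use the following consequence of \cite[Theorem 3.5.3]{BO08}. If $D$ is a unital nuclear C$^*$-algebra and $\vartheta:D\to\pi(\cC)'$ is u.c.p., then
\begin{equation}\label{eq: nuclear}
d\ot T\longmapsto\vartheta(d)\pi(T)\quad\text{is contractive on } D\ot_{\max}\cC=D\ot_{\min}\cC.
\end{equation}

\subsection{Relatively biexact groups}
Let $\cG$ be a nonempty family of subgroups of $\Gamma$. A subset of $\Gamma$ is {\it small relative to $\cG$} if it is covered by finitely many sets $s\Sigma t$ with $s,t\in\Gamma$ and $\Sigma\in\cG$. Let $c_0(\Gamma;\cG)\subset\ell^\infty\Gamma$ be the norm closure of the functions with small support. The group $\Gamma$ is {\it biexact relative to $\cG$} \cite[Definition 15.1.2]{BO08} if it is exact and there is a map $\mu:\Gamma\to{\rm Prob}(\Gamma)$ such that
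$$\big(x\mapsto\|\mu(sxt)-s\cdot\mu(x)\|_1\big)\in c_0(\Gamma;\cG)\qquad\text{for all }s,t\in\Gamma.$$
Biexactness is the case $\cG=\{\{e\}\}$. A product $\times_{i=1}^n\Gamma_i$ of biexact groups is biexact relative to $\{\Gamma_{\hat i}\}_{i=1}^n$ \cite[Lemma 15.3.3]{BO08}.

For $M=N\rtimes\Gamma$ define
$$\cH_\cG(M)=\{\xi\in L^2(M^\omega)\mid\Pi_S^\omega\xi=0\text{ for every small set }S\}.$$
This closed subspace is invariant under left and right multiplication by $N$ and by each $u_g$. By normality it is an $M$-$M$-subbimodule.

\begin{prop}\label{prop: group}
If $\Gamma$ is biexact relative to $\cG$ and $M=N\ovt L\Gamma$, then $\cH=\cH_\cG(M)$ has property $(*)$.
\end{prop}

\begin{proof}
By the definition of $\cH$, the map $\Theta$ vanishes on $1\ot c_0(\Gamma;\cG)$. Define u.c.p.\ maps on $\ell^\infty\Gamma$ by
$$(\mu^*f)(x)=\sum_{g\in\Gamma}\mu(x)(g)f(g),\qquad\vartheta(f)=\Theta(1\ot\mu^*f).$$
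Modulo $c_0(\Gamma;\cG)$, the function $\mu^*f$ is invariant under right translations and $\mu^*(s\cdot f)=s\cdot\mu^*f$. Hence $\vartheta(f)$ commutes with every $\pi(u_t^\op)$, and
$$\vartheta(s\cdot f)=\pi(u_s)\vartheta(f)\pi(u_s)^*.$$
Since $1\ot\mu^*f$ commutes with $N$ and $JNJ$, the operator $\vartheta(f)$ also commutes with $\pi(N)$ and $\pi(JNJ)$. As $\pi$ is normal on $JMJ$, we conclude that $\vartheta(f)\in\pi(\cC)'$.

On the Stinespring space of $\vartheta$, the unitaries $f\ot\xi\mapsto s\cdot f\ot\pi(u_s)\xi$ make the Stinespring representation covariant. Compressing back to $\cH$ yields a u.c.p.\ map from the full crossed product $D=\ell^\infty\Gamma\rtimes\Gamma$ into $\pi(\cC)'$, which sends $fs$ to $\vartheta(f)\pi(u_s)$. Because $\Gamma$ is exact, $D$ is nuclear and equals the reduced crossed product \cite[Theorems 4.3.4 and 5.1.7]{BO08}. So $C^*_\lambda(\Gamma)\ot_{\min}\cC\subset D\ot_{\min}\cC$, and \eqref{eq: nuclear} gives property $(*)$ with $K_0=C^*_\lambda(\Gamma)$.
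\end{proof}

\subsection{Biexact von Neumann algebras}
We recall the definition from \cite{DKEP23,DP23} in the tracial case. For $T\in\B(L^2K)$ let $\|T\|_{\infty,1}=\sup\{|\langle Ta,b\rangle|:a,b\in(K)_1\}$. Let $\mathbb K^{\infty,1}(K)\subset\B(L^2K)$ be the closure of the compact operators in this norm, and put
$$\bS(K)=\{T\in\B(L^2K)\mid[T,x]\in\mathbb K^{\infty,1}(K)\text{ for all }x\in JKJ\}.$$
Let $\bS(K)^\sharp$ consist of those $\rho\in\bS(K)^*$ for which $K\times K\ni(a,b)\mapsto\rho(aTb)$ is separately normal for every $T\in\bS(K)$. Then $K$ is {\it biexact} if there are nets of u.c.p.\ maps $\phi_i:K\to\mathbb M_{n(i)}(\C)$ and $\psi_i:\mathbb M_{n(i)}(\C)\to\bS(K)$ such that $\rho(\psi_i\phi_i(a))\to\rho(a)$ for all $a\in K$ and $\rho\in\bS(K)^\sharp$.

\begin{prop}\label{prop: algebra}
If $K$ is biexact and $M=N\ovt K$, then $\cH=L^2(M^\omega)\ominus L^2(N^\omega\ovt K)$ has property $(*)$.
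\end{prop}

\begin{proof}
The subspace $\cH\cap M^\omega$ is dense in $\cH$; let $x,y$ belong to it. If $r$ is the rank one projection onto $b\in K$, where $\|b\|_2=1$, then $(1\ot r)^\omega x=E_{N^\omega}(xb^*)b=0$. Hence $\Theta(1\ot T)=0$ for compact $T$. Lemma~\ref{lem: GT}, applied to bounded representatives of $x$ and $y$, gives
$$|\langle\Theta(1\ot T)x,y\rangle|\le2\|T\|_{\infty,1}\|x\|\|y\|,\qquad T\in\B(L^2K).$$
Therefore $\Theta$ vanishes on $1\ot\mathbb K^{\infty,1}(K)$.

For $T\in\bS(K)$, it follows that $\vartheta(T)=\Theta(1\ot T)$ commutes with $\pi(JKJ)$. It also commutes with $\pi(N)$ and $\pi(JNJ)$, so $\vartheta(T)\in\pi(\cC)'$ by normality. The functionals $\langle\vartheta(\cdot)\xi,\eta\rangle$ with $\xi,\eta\in\cH$ lie in $\bS(K)^\sharp$. Thus $\vartheta\psi_i\phi_i(a)\to\pi(a)$ weakly for all $a\in K$. By \eqref{eq: nuclear} for $D=\mathbb M_{n(i)}(\C)$, each map $a\ot T\mapsto\vartheta\psi_i\phi_i(a)\pi(T)$ is contractive on $K\ot_{\min}\cC$. Passing to the limit gives property $(*)$ with $K_0=K$.
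\end{proof}

\section{Relative solidity}\label{sec: solid}

The following proposition is the key step. It produces a central functional with prescribed values on all of $M$, without any approximation property.

\begin{prop}\label{prop: key}
In Notation~\ref{nota: H}, suppose that $\cH$ has property $(*)$. Let $Q\subset pMp$ be a von Neumann subalgebra and let $\xi\in p\cH p$ satisfy $v\xi=\xi v$ for all $v\in Q$. Then there is a $Q$-central positive functional $\varphi$ on $\langle M,e_N\rangle$ such that
$$\varphi(x)=\langle\xi x,\xi\rangle\qquad\text{for all }x\in M.$$
\end{prop}

\begin{proof}
By Arveson's theorem, the representation of $K_0\ot_{\min}\cC$ given by $(*)$ extends to a u.c.p.\ map
$$\Psi:K_0\ot_{\min}\B(L^2M)\to\B(\cH).$$
Its multiplicative domain contains $K_0\ot_{\min}\cC$. Define a positive linear map by
$$\Phi(T)=\Psi(1\ot T^\op),\qquad T\in\langle M,e_N\rangle.$$
Since $T$ commutes with $JNJ$, the operator $T^\op$ commutes with $N$. Thus $1\ot T^\op$ commutes with $K_0\ot1$ and with $1\ot N$, both of which lie in the multiplicative domain. Consequently $\Phi(T)$ commutes with $\pi(K_0)$ and $\pi(N)$. As $K_0$ and $N$ generate $M$ and $\pi|_M$ is normal, we obtain
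\begin{equation}\label{eq: commute}
\Phi(T)\in\pi(M)'.
\end{equation}
The multiplicative domain also contains $1\ot JMJ$. So for every $x\in M$,
\begin{equation}\label{eq: module}
\Phi(x)=\pi(x^\op),\qquad\Phi(xT)=\Phi(T)\pi(x^\op),\qquad\Phi(Tx)=\pi(x^\op)\Phi(T).
\end{equation}

Put $\varphi(T)=\langle\Phi(T)\xi,\xi\rangle$. Its values on $M$ are as required. For $v\in Q$, \eqref{eq: commute} and \eqref{eq: module} give
\begin{align*}
\varphi(vT)&=\langle\Phi(T)(\xi v),\xi\rangle=\langle\Phi(T)(v\xi),\xi\rangle\\
&=\langle\Phi(T)\xi,v^*\xi\rangle=\langle\Phi(T)\xi,\xi v^*\rangle=\varphi(Tv).\qedhere
\end{align*}
\end{proof}

We pass to crossed products by comultiplication, as in \cite{PV14}.

\begin{prop}\label{prop: crossed}
Let $\Gamma$ be biexact relative to $\cG$, let $M=N\rtimes\Gamma$, and let $Q\subset pMp$ be a von Neumann subalgebra. Then the conclusion of Proposition~\ref{prop: key} holds for every $Q$-central vector $\xi\in p\cH_\cG(M)p$.
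\end{prop}

\begin{proof}
Put $\cM=M\ovt L\Gamma$ and define $\Delta:M\to\cM$ by $\Delta(au_g)=au_g\ot u_g$. The induced isometry $L^2(M^\omega)\to L^2(\cM^\omega)$ is $M$-bimodular via $\Delta$. It maps $\cH_\cG(M)$ into $\cH_\cG(\cM)$, because $\Delta$ intertwines the projections $\Pi_S$. Apply Propositions~\ref{prop: group} and~\ref{prop: key} to $\cM$, $\Delta(Q)$ and the image of $\xi$. We obtain a $\Delta(Q)$-central positive functional $\tilde\varphi$ on $M\ovt\B(\ell^2\Gamma)$ with $\tilde\varphi(\Delta(x))=\langle\xi x,\xi\rangle$ for $x\in M$.

The matrix units $u_ge_Nu_h^*$ identify $\langle M,e_N\rangle$ with $N\ovt\B(\ell^2\Gamma)$, and $x\in M$ corresponds to the matrix $(E_N(u_g^*xu_h))_{g,h}$. Conjugating by the unitary $\sum_gu_g\ot e_{g,g}$ gives a $*$-homomorphism $\iota:\langle M,e_N\rangle\to M\ovt\B(\ell^2\Gamma)$. It is normal and $\iota(au_s)=\sum_hau_s\ot e_{sh,h}$, so $\iota|_M=\Delta$. Take $\varphi=\tilde\varphi\circ\iota$.
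\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
For $s,t\in\Gamma$, $\Sigma\in\cG$ and $x\in M$ we have
\begin{equation}\label{eq: coset}
\Pi_{s\Sigma t}(x)=u_sE_{N\rtimes\Sigma}(u_s^*xu_t^*)u_t.
\end{equation}

(1) Assume that $P\not\prec N\rtimes\Sigma$ for all $\Sigma\in\cG$. We claim that $\inf_{w\in\cU(P)}\|\Pi_Sw\|_2=0$ for every small set $S\subset\bigcup_{k=1}^ls_k\Sigma_kt_k$. Otherwise, by \eqref{eq: coset} and Theorem~\ref{thm: Popa}(2), the diagonal copy of $P$ intertwines into $\bigoplus_kN\rtimes\Sigma_k$ inside $\bigoplus_kM$. Theorem~\ref{thm: Popa}(3) then gives $P\prec N\rtimes\Sigma_k$ for some $k$ (cf.\ \cite[Remark 2.3]{DHI19}), and the claim follows.

We can therefore choose a net $w_i\in\cU(P)$ with $\|\Pi_Sw_i\|_2\to0$ for every small $S$. For a cofinal ultrafilter $\omega$, the vector $\xi=(w_i)$ lies in $p\cH_\cG(M)p$ and is central for $P'\cap pMp$. Moreover $\langle\xi x,\xi\rangle=\tau(px)$ for $x\in M$. By Proposition~\ref{prop: crossed}, $P'\cap pMp$ is amenable relative to $N$.

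(2) Suppose that the assertion fails for some $\varepsilon>0$. Choose a counterexample for each triple $(F,\delta,S)$, and a cofinal ultrafilter $\omega$ on the directed set of triples. We obtain $x\in Q'\cap pM^\omega p$ with $\|x-\Pi_S^\omega x\|_2\ge\varepsilon$ for all small $S$.

If $S=\bigcup_{k=1}^ls_k\Sigma_kt_k$, then $1-\Pi_S=\prod_k(1-\Pi_{s_k\Sigma_kt_k})$. By \eqref{eq: coset} this maps $M$ into $M$ and is bounded for the operator norm. So $\Pi_S^\omega$ preserves $L^2(M^\omega)$. As $S$ increases through such sets, $x-\Pi_S^\omega x$ thus converges to the orthogonal projection $\xi$ of $x$ onto $\cH_\cG(M)$, and $\|\xi\|\ge\varepsilon$. This projection is $M$-bimodular, so $\xi=p\xi p$ is $Q$-central. Proposition~\ref{prop: crossed} gives a nonzero $Q$-central positive functional on $p\langle M,e_N\rangle p$ that is normal on $pMp$. By Section~\ref{sec: relam}, this contradicts the hypothesis on $Q$.
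\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\cH$ be as in Proposition~\ref{prop: algebra}. If $P\not\prec N$, choose $w_k\in\cU(P)$ with $\|E_N(w_kb)\|_2\to0$ for all $b\in K$, and a free ultrafilter $\omega$ on $\mathbb N$. Then $\xi=(w_k)\in p\cH p$, and Proposition~\ref{prop: key} for $Q=P'\cap pMp$ proves (1). In the situation of (2), Proposition~\ref{prop: key} and Section~\ref{sec: relam} show that $p\cH p$ has no nonzero $Q$-central vector. Hence every element of $Q'\cap pM^\omega p$ is orthogonal to $\cH$.
\end{proof}

\section{Proofs of Theorem~\ref{A} and Corollary~\ref{D}}\label{sec: proofs}

In this section $\Gamma=\times_{i=1}^n\Gamma_i$ and $\Lambda$ are as in Theorem~\ref{A}. We use Notation~\ref{nota: ME} and put $M=L\Lambda$. Both parts of the theorem rest on the next proposition.

\begin{prop}\label{prop: partition}
Let $M=P_1\ovt P_2$. Assume either that $\Lambda$ is i.c.c., or that $\Lambda=\Lambda_1\times\Lambda_2$ and $P_j=L\Lambda_j$. Then there is a partition $T_1\sqcup T_2=\{1,\dots,n\}$ such that $\beta(P_j)\prec^sB\ovt L\Gamma_{T_j}$ for $j=1,2$.
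\end{prop}

\begin{proof}
Write $G=\Gamma\times\Gamma=\times_{k=1}^{2n}G_k$, where the first $n$ factors form the first copy of $\Gamma$. Let $\alpha_2,\beta_2$ be the embeddings associated with the coupling $\Omega\times\Omega$ of $G$ and $\Lambda\times\Lambda$. Up to the order of the tensor factors they are $\alpha\ot\alpha$ and $\beta\ot\beta$. Let $\sigma$ be the automorphism of $M\ovt M$ that exchanges the two copies of $P_1$ and fixes both copies of $P_2$. With $\cN=A\ovt A\ovt B\ovt B$, define
$$\theta=(\id_{A\ovt A}\ot\beta_2\sigma)\circ\alpha_2:LG\to\cN\ovt LG,\qquad z_{k,l}=z\big(\theta(LG_{\hat k}),\cN\ovt LG_{\hat l}\big).$$
By Lemma~\ref{lem: z}(1), each $z_{k,l}$ commutes with $\theta(LG)$.

We first show that $\bigvee_lz_{k,l}=1$ for every $k$. Suppose that $q=1-\bigvee_lz_{k,l}$ is nonzero. Then $\theta(LG_{\hat k})q\not\prec\cN\ovt LG_{\hat l}$ for all $l$. Theorem~\ref{B}, applied to the trivial action $G\car\cN$, shows that $\theta(LG_k)q$ is amenable relative to $\cN$. Let $\varphi$ be a functional witnessing this. The automorphism $\sigma$ is implemented by a unitary on $\ell^2(\Lambda\times\Lambda)$. So by Lemma~\ref{lem: beta}(1), $\theta$ extends to a unital $*$-homomorphism $\B(\ell^2G)\to\cN\ovt\B(\ell^2G)$. Then $f\mapsto\varphi(q\theta(f)q)/\tau(q)$ is a $G_k$-invariant mean on $\ell^\infty G$, although $G_k$ is nonamenable.

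Next, $z_{k,l}z_{k',l}=0$ whenever $k\neq k'$. Otherwise, since $G_k\subset G_{\widehat{k'}}$, Lemma~\ref{lem: z}(4) would give $\theta(LG)\prec\cN\ovt LG_{\hat l}$. Lemma~\ref{lem: beta}(2) for $\alpha_2$ would imply $\beta_2(M\ovt M)\prec B\ovt B\ovt LG_{\hat l}$. The same lemma for $\beta_2$ would then yield $LG\prec LG_{\hat l}$, which is false as $G_l$ is infinite.

Thus the square matrix $(\tau(z_{k,l}))$ has all row sums at least $1$ and all column sums at most $1$. So no column vanishes. Fix $i\le n$ and choose $k$ with $z_{k,i}\neq0$. If $k>n$, then $\theta(L\Gamma\ot1)\prec\cN\ovt LG_{\hat i}$, and Lemma~\ref{lem: beta}(2) for $\alpha$ gives
$$1_A\ot\beta_2\sigma(M\ot1)\prec A\ovt B\ovt B\ovt LG_{\hat i}.$$
Now $\sigma(M\ot1)$ contains $P_2\ot1$. Take a finite trace projection witnessing this intertwining, and apply the trace on $A$ and on the second copies of $B$ and $L\Gamma$. A spectral projection of the result shows that $\beta(P_2)\prec B\ovt L\Gamma_{\hat i}$. If $k\le n$, the same argument with $\sigma(1\ot M)\supset P_1\ot1$ gives $\beta(P_1)\prec B\ovt L\Gamma_{\hat i}$.

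We now prove that $z=z(\beta(P_j),B\ovt L\Gamma_{\hat i})$ is always $0$ or $1$. The expectation $E=E_{\beta(B)}$ commutes with all $\Pi_S$, so it preserves tightness over $B\ovt L\Gamma_{\hat i}$. Hence $\beta(\cU(P_j))E(z)$ is tight, and $zE(z)=E(z)$ by Lemma~\ref{lem: z}(3). Taking traces gives $\|E(z)\|_2=\|z\|_2$, so $z\in\beta(B)$. By Lemma~\ref{lem: z}(1) we get $z\in\beta(M'\cap B)$. If $\Lambda$ is i.c.c., then $M'\cap B=L^\infty(Y)^\Lambda=\C$. If $P_j=L\Lambda_j$, note that
$$\beta(v_\lambda)(b\ot1)z=(v_\lambda bv_\lambda^*\ot1)\beta(v_\lambda)z,\qquad\lambda\in\Lambda_j,\ b\in\cU(L^\infty(Y)).$$
Lemma~\ref{lem: z}(3) shows that the range of $z$ is invariant under each $b\ot1=\beta(b)$. Thus $z$ is central in the factor $\beta(B)$, and again $z\in\{0,1\}$.

Let $T_2=\{i\mid\beta(P_1)\prec^sB\ovt L\Gamma_{\hat i}\}$ and let $T_1$ be its complement. We have shown that $\beta((P_j)_1)$ is tight over $B\ovt L\Gamma_{\hat i}$ for every $i\notin T_j$. It is therefore tight over $B\ovt L\Gamma_{T_j}$, and Lemma~\ref{lem: z} finishes the proof.
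\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Part (1) follows from Proposition~\ref{prop: partition} and Lemma~\ref{lem: Sako}.

For part (2), take $T_1,T_2$ from Proposition~\ref{prop: partition} and let $\Delta:M\to M\ovt M$ be the comultiplication. By symmetry and Theorem~\ref{thm: DHI}(2), it suffices to find a subgroup $\Sigma<\Lambda$ with $P_1\prec^sL\Sigma$ and $L\Sigma\prec^sP_1$.

\medskip
\noindent{\bf Step 1.} {\it We have $\Delta(P_1)\prec^sM\ovt P_1$.}

Put $\cM=B\ovt L\Gamma$, $N=B\ovt L\Gamma_{T_1}$ and $\tilde\beta=\id_M\ot\beta$. For finite $F\subset\Gamma_{T_2}$, the projection $r_F=\Pi_{\Gamma_{T_1}\times F}\in\langle\cM,e_N\rangle$ has finite trace, and $r_{\{e\}}=e_N$. We also write $\|\cdot\|_{\Tr}$ for the $2$-norm on $M\ovt\langle\cM,e_N\rangle$.

Since $\beta(P_1)\prec^sN$, there is a finite $F\ni e$ such that $\|r_F(\beta(u))\|_2\ge3/4$ for all $u\in\cU(P_1)$. For the same reason there is a finite trace projection $f\in\beta(P_1)'\cap\langle\cM,e_N\rangle$ with $\|(1-f)r_F\|_{\Tr}\le1/4$. Expanding $u$ in its Fourier series and using \eqref{eq: Fourier}, we find
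$$\|(1\ot r_F)\tilde\beta(\Delta(u))(1\ot e_N)\|_{\Tr}=\|r_F(\beta(u))\|_2\ge3/4.$$
Define $\eta(x)=(1\ot f)\tilde\beta(x)(1\ot f)$ for $x\in M\ovt M$. As $e_N\le r_F$, the triangle inequality gives
\begin{equation}\label{eq: lower}
\|\eta(\Delta(u))\|_{\Tr}\ge1/4\qquad\text{for all }u\in\cU(P_1).
\end{equation}

Define $R:P_2\to L^2(\langle\cM,e_N\rangle)$ by $R(b)=f\beta(b)f$. We claim that $R$ is a compact operator on the Banach space $P_2$. Let $b_k\in(P_2)_1$ tend weakly to $0$. The sequence $\beta(b_k)$ is tight over $B\ovt L\Gamma_{T_2}$. Together with Lemma~\ref{lem: beta}(3), this gives $\|r_{F'}(\beta(b_k))\|_2\to0$ for every finite $F'\subset\Gamma_{T_2}$. Hence
$$\|r_{F'}\beta(b_k)r_{F'}\|_{\Tr}^2=\sum_{g,h\in F'}\|r_{\{gh^{-1}\}}(\beta(b_k))\|_2^2\to0.$$
Since $\|f-fr_{F'}\|_{\Tr}\to0$ as $F'$ increases, $\|R(b_k)\|_{\Tr}\to0$. The claim follows.

Let $x_j\in P_2$ be the coefficients of $x\in(M\ovt P_1)\ovt P_2$ with respect to an orthonormal basis $(a_j)\subset M\ovt P_1$. We next check that
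\begin{equation}\label{eq: Parseval}
\|\eta(x)\|_{\Tr}^2=\sum_j\|R(x_j)\|_{\Tr}^2.
\end{equation}
Any $\zeta,\zeta'\in R(P_2)$ commute with $\beta(P_1)$. So $a\mapsto\langle\tilde\beta(a)(1\ot\zeta),1\ot\zeta'\rangle$ is a normal tracial functional on the factor $M\ovt P_1$, and equals $\langle\zeta,\zeta'\rangle\tau$. Thus $U(a\ot\zeta)=\tilde\beta(a)(1\ot\zeta)$ defines an isometry on $L^2(M\ovt P_1)\ot\overline{R(P_2)}$. For an elementary tensor $x$, the vector $\eta(x)$ lies in the range of $U$, and $\langle\eta(x),U(a_j\ot\zeta)\rangle=\langle R(x_j),\zeta\rangle$. Both facts extend to all $x$, because $\eta$ and $R$ are continuous from the weak$^*$ to the weak topology. This proves \eqref{eq: Parseval}.

Choose a finite rank projection $p_0$ on $L^2(\langle\cM,e_N\rangle)$ with $\|(1-p_0)R\|\le1/8$. For $\|x\|\le1$, Lemma~\ref{lem: GT} gives $\sum_j\|(1-p_0)R(x_j)\|_{\Tr}^2\le1/32$. Write $\|p_0R(b)\|_{\Tr}^2=\sum_{s=1}^d|\rho_s(b)|^2$ with $\rho_s\in(P_2)_*$. By \eqref{eq: lower} and \eqref{eq: Parseval},
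$$\sum_{s=1}^d\|(\id_{M\ovt P_1}\ot\rho_s)(\Delta(u))\|_2^2\ge\frac1{16}-\frac1{32}>0\qquad\text{for all }u\in\cU(P_1).$$
Each $\rho_s$ is a norm limit of functionals $\tau(\cdot\,b)$ with $b\in P_2$. So Theorem~\ref{thm: Popa}(2) yields $\Delta(P_1)\prec M\ovt P_1$. Finally $\Delta(M)'\cap(M\ovt M)=\C$ because $\Lambda$ is i.c.c., and Lemma~\ref{lem: z}(1) completes Step 1.

\medskip
Theorem~\ref{thm: DHI}(1) now provides decreasing subgroups $\Sigma_k<\Lambda$ with $P_1\prec L\Sigma_k$ for all $k$ and $P_2\prec LH$, where $H=\bigcup_kC_\Lambda(\Sigma_k)$. Since $P_1$ is regular in the factor $M$, we have $P_1\prec^sL\Sigma_k$ by \cite[Lemma 2.4]{DHI19}.

\medskip
\noindent{\bf Step 2.} {\it We have $L\Sigma_k\prec P_1$ for some $k$.}

Take a projection $p\in P_2$, a $*$-homomorphism $\psi:pP_2p\to LH$ and a nonzero partial isometry $w\in Mp$ with $\psi(b)w=wb$ for $b\in pP_2p$. Put $q=ww^*$.

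Finite products of nonamenable biexact groups are properly proximal, and properly proximal groups are not inner amenable \cite{BIP21}. Proper proximality is invariant under measure equivalence \cite{IPR24}. Hence $\Lambda$ is not inner amenable, and $M$ does not have property Gamma \cite{Ef75}. Neither does $pP_2p$. By \cite[Theorem 2.1]{Co76}, finitely many unitaries of $pP_2p$ act by conjugation with spectral gap on $L^2(pP_2p)\ominus\C p$. Tensoring with $L^2P_1$, we see that a bounded sequence $x_k\in pMp$ which asymptotically commutes with $pP_2p$ satisfies
\begin{equation}\label{eq: gap}
\|x_k-\tau(p)^{-1}E_{P_1}(x_k)p\|_2\to0.
\end{equation}

Suppose that $L\Sigma_k\not\prec P_1$ for all $k$, and fix $k$. Theorem~\ref{thm: Popa}(2) lets us choose $h_1,h_2,\ldots\in\Sigma_k$ inductively so that $\|E_{P_1}(w^*v_{h_s}^*v_{h_t}w)\|_2\le1/k$ whenever $s<t$. The projections $q_t=v_{h_t}qv_{h_t}^*$ satisfy $\|\sum_{t=1}^lq_t\|_2\ge l\tau(q)$ for all $l$. So $\tau(q_sq_t)\ge\tau(q)^2/2$ for some $s<t$. Put $g_k=h_s^{-1}h_t\in\Sigma_k$ and $x_k=w^*v_{g_k}w$. Then
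$$\|x_k\|_2^2=\tau(q_sq_t)\ge\tau(q)^2/2,\qquad\|E_{P_1}(x_k)\|_2\le1/k.$$
The sequence $v_{g_k}$ asymptotically commutes with $LH$, and $[x_k,b]=w^*[v_{g_k},\psi(b)]w$ for $b\in pP_2p$. This contradicts \eqref{eq: gap}.

\medskip
\noindent{\bf Step 3.} {\it For $\Sigma=\Sigma_k$ as in Step 2, we have $L\Sigma\prec^sP_1$.}

Let $z=z(L\Sigma,P_1)\neq0$. The set $\{v_gz\mid g\in\Sigma\}$ is tight over $P_1$. So for each $\varepsilon>0$ there are orthonormal $b_1,\dots,b_d\in P_2$ such that
$$\Big\|v_gz-\sum_{s=1}^dE_{P_1}(v_gzb_s^*)b_s\Big\|_2\le\varepsilon\qquad\text{for all }g\in\Sigma.$$
By Step 1 and Lemma~\ref{lem: z}(3), each set $\Delta((P_1)_1)\Delta(b_s)$ is tight over $M\ovt P_1$. Hence so is $\{\Delta(v_gz)\mid g\in\Sigma\}$. Multiplying on the left by $v_g^*\ot1$, we see that $\{(1\ot v_g)\Delta(z)\mid g\in\Sigma\}$ is tight over $M\ovt P_1$. Now apply $\tau\ot\id$. Since $(\tau\ot\id)\Delta(z)=\tau(z)1$, the set $\{v_g\mid g\in\Sigma\}$ is tight over $P_1$. By Lemma~\ref{lem: z}, $L\Sigma\prec^sP_1$. This completes the proof. \hfill$\square$

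\subsection{Proof of Corollary~\ref{D}}
The first assertion is immediate from Theorem~\ref{A}(2). Let $\cO$ be the ring of integers of a totally real field of degree $n$, and put $\Lambda=\cO^2\rtimes\SL_2(\cO)$. The real embeddings realize $\Lambda$ as a lattice in $(\mathbb R^2\rtimes\SL_2(\mathbb R))^n$. So $\Lambda$ is measure equivalent to $(\Z^2\rtimes\SL_2(\Z))^n$, and the nonamenable group $\Z^2\rtimes\SL_2(\Z)$ is biexact \cite{Oz09}.

Nonzero vectors of $\cO^2$ have infinite $\SL_2(\cO)$-orbits. The commutator of $w\in\cO^2$ with $(v,h)\in\Lambda$ is $(1-h)w$. These two facts show that $\Lambda$ is i.c.c.\ and that every nontrivial normal subgroup contains a nonzero vector of $\cO^2$. If $b$ is a nonzero coordinate of that vector, applying elementary matrices shows that the subgroup contains $b\cO^2$. Thus any two nontrivial normal subgroups intersect nontrivially, and $\Lambda$ is not a nontrivial direct product. \hfill$\square$

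\end{document}
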